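\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calH}{\mathcal H}
\newcommand{\calVs}{\mathcal V_{\sigma}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calT}{\mathcal T}
\newcommand{\sfV}{\mathsf V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Stationary small-time stabilization of Navier--Stokes equations]{Small-time stabilization of the two and three dimensional incompressible Navier--Stokes equations by stationary feedback laws}
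\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a continuous, time-independent feedback law that locally stabilizes the internally controlled Navier--Stokes equations in small time, in dimension two or three and around any Lipschitz steady state. The same law serves for all $T$: every Leray--Hopf solution starting within $L^2$ distance $e^{-C/T}$ of the steady state reaches it by time $T$. For the fluid at rest this radius is optimal, the law is explicit, and it brings solutions of any size to rest in finite time. We also obtain stabilization at rate $\lambda$ with cost $e^{C\sqrt\lambda}$ and $O(\lambda^{d/2})$ actuators.
\end{abstract}
\maketitle

\section{Introduction}
Fix $d\in\{2,3\}$, a smooth bounded connected domain $\Omega\subset\R^d$, and any nonempty open set $\omega\subset\Omega$. This paper concerns the controlled Navier--Stokes system
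\begin{equation}\label{NS}
\begin{cases}
y_t-\Delta y+(y\cdot\nabla)y+\nabla p=f_e+1_\omega f&\text{in }\Omega,\\
\dv y=0&\text{in }\Omega,\\
y=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $f(t)\in L^2(\Omega)^d$ is the control and $f_e\in L^2(\Omega)^d$ is a fixed force. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\Omega)$, and we work in the spaces
\begin{gather*}
\calH:=\{y\in L^2(\Omega)^d:\ \dv y=0\text{ in }\Omega,\ y\cdot n=0\text{ on }\partial\Omega\},\qquad
\calVs:=\calH\cap H^1_0(\Omega)^d.
\end{gather*}
The target is a steady state $y_e\in\calVs\cap W^{1,\infty}(\Omega)^d$ of \eqref{NS} with $f=0$. It may be large and unstable. When $y_e=0$ we take $f_e=0$.

A \emph{feedback law} is a map $U:\R\times\calH\to L^2(\Omega)^d$, and its \emph{closed-loop system} is \eqref{NS} with
\begin{equation}\label{loop}
f(t)=U(t;y(t)-y_e).
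\end{equation}
The law is \emph{stationary} if it does not depend on $t$. By a \emph{solution} we always mean a Leray--Hopf solution with initial state $y_0\in\calH$ (Definition \ref{def-sol}). For $d=3$ we claim no uniqueness, and our stabilization estimates hold for every solution.

\medskip
Local exact controllability of \eqref{NS} goes back to the Carleman estimates of Fursikov--Imanuvilov \cite{FI}; see \cite{FGIP}. The control cost $e^{C/T}$ is due to Chaves-Silva--Lebeau \cite{CSL} for the Stokes system, and to Buffe--Takahashi \cite{BuT} for the Oseen system. Local exponential stabilization by Riccati methods is also well developed; see for instance \cite{BaT,BRS}.

Small-time stabilization of parabolic equations was obtained by Coron--Nguyen \cite{CN} for the one dimensional heat equation, and by Xiang \cite{X-heat} in any dimension. Our starting point is Xiang's theorem \cite{X-NS} for \eqref{NS} with $d=2$ and $y_e=0$. For each $T$ it gives a $T$-periodic law, piecewise constant in time and bounded by $\min\{1,2\|y\|^{1/2}\}$, under which the origin is stable and solutions starting in some ball of radius $\Lambda_T$ vanish after time $2T$. The rapid stabilization estimate behind that theorem has recently been extended in two directions. Xiang--Xiao--Zhang \cite{XXZ} obtained the cost $e^{C\sqrt\lambda}$ around two dimensional steady states with an infinite dimensional feedback, and they left open the finite dimensional version for non-self-adjoint equations. Calle--Guzm\'an--Parada--Prada \cite{CGPP} treated $y_e=0$ with disturbances, including $d=3$ for data bounded in $H^1$ and small in $L^2$.

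The small-time laws of \cite{CN,X-heat,X-NS} all use a clock: their gain blows up at times fixed in advance. Time-independent finite time laws are known for the heat equation when the control acts on the whole domain (see \cite{FLO} and its references). In dimension one, Polyakov--Coron--Rosier \cite{PCR} designed a boundary control with state-dependent switchings. We know of no earlier continuous stationary law giving finite time stabilization from an arbitrary control region, even for the multidimensional heat equation.

\medskip
We construct such a law by combining three ingredients.
\begin{itemize}
\item The clock is replaced by a function $\Theta(z)$ of the state, defined by an equation $V_\Theta(z)=1$, where $(V_\theta)$ is a monotone family of quadratic forms. This is the idea of Korobov's controllability function \cite{Kor}. The work lies in finding a family suited to \eqref{NS}.
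\item Each $V_\theta$ is a multiple of the kinetic energy plus a \emph{smoothing} form, as is the frequency Lyapunov functional of \cite{X-heat,X-NS}. Its evolution can therefore be followed with the energy inequality alone, which lets us treat weak solutions in dimension three.
\item Around $y_e\neq0$ the family comes from a weighted minimal energy problem. It relies on an observability inequality for the Oseen system in which only exponentially weighted local averages are observed.
\end{itemize}

The following three theorems are proved in Sections \ref{sec-rap}, \ref{sec-null} and \ref{sec-fin}. The last one is the main result. Constants depend on $(\Omega,\omega,y_e)$, and on $\alpha$ where it appears.

\begin{theorem}[Quantitative rapid stabilization with finitely many actuators]\label{thm-rap}
There is $C>0$ with the following property. For every $\lambda\ge1$ there is $\mathcal F_\lambda\in\calL(\calH,L^2(\Omega)^d)$, of rank at most $C\lambda^{d/2}$, such that every solution of \eqref{NS} with $f=\mathcal F_\lambda(y-y_e)$ and $\|y_0-y_e\|\le e^{-C\sqrt\lambda}$ satisfies
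\[
\|y(t)-y_e\|+\|f(t)\|\le e^{C\sqrt\lambda}e^{-\lambda t}\|y_0-y_e\|,\qquad t\ge0.
\]
\end{theorem}

\begin{theorem}[Quantitative null controllability and optimal radius]\label{thm-null}\leavevmode
\begin{itemize}
\item[(i)] There is $C>0$ such that, if $T\in(0,1]$ and $\|y_0-y_e\|\le e^{-C/T}$, then there are a control $f$ and a solution of \eqref{NS} with $y(T)=y_e$ and $\|f\|_{L^\infty(0,T;L^2)}\le e^{C/T}\|y_0-y_e\|$.
\item[(ii)] Suppose that $y_e=0$ and $\Omega\setminus\overline\omega\ne\emptyset$. There are $\xi\in\calH$ with $\|\xi\|=1$ and $c,\eps_0\in(0,1)$ such that the following holds. If $0<\eps\le\eps_0$, $\|f\|_{L^2(0,T;L^2)}\le1$, and a solution with $y_0=\eps\xi$ vanishes at time $T$, then $T\ge c/|\log\eps|$.
\end{itemize}
\end{theorem}

\begin{theorem}[Small-time stabilization by a stationary feedback law]\label{thm-main}
Let $\alpha\in(0,1)$. There exist $C>0$ and a stationary law $U:\calH\to L^2(\Omega)^d$, continuous on $\calH$ and of class $C^1$ on $\calH\setminus\{0\}$, with
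\begin{equation}\label{U-bound}
\|U(z)\|\le\min\{1,\|z\|^\alpha\},\qquad z\in\calH,
\end{equation}
such that the closed-loop system \eqref{NS}--\eqref{loop} has the following properties.
\begin{itemize}
\item[(i)] (Existence) Every $y_0\in\calH$ gives a global solution, which is unique if $d=2$.
\item[(ii)] (Small-time stabilization) For every $T\in(0,1]$, every solution with $\|y_0-y_e\|\le e^{-C/T}$ satisfies $y(t)=y_e$ for all $t\ge T$.
\item[(iii)] (Uniform stability) The solutions in (ii) satisfy
\[
\|y(t)-y_e\|\le\|y_0-y_e\|^{\alpha T/(T-t)},\qquad 0\le t<T.
\]
\item[(iv)] (Number of actuators) For $r\in(0,1/2]$, the values of $U$ on $\{\|z\|\ge r\}$ span a space of dimension at most $C|\log r|^d$.
\item[(v)] (Global finite time stabilization) If $y_e=0$, then $U$ is explicit and $\calH$-valued, and every solution vanishes for $t\ge C+\tau_1^{-1}\log(1+\|y_0\|)$, whatever the size of $y_0\in\calH$.
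\end{itemize}
\end{theorem}

Here $(\tau_i,e_i)_{i\ge1}$ are the eigenvalues and eigenfunctions of the Stokes operator. Near the origin, the law in (v) is
\[
U(y)=-\frac1{2\theta^2}\sum_i\mu_i(\theta)(y,e_i)e_i,\qquad
\mu_i(\theta):=\cosh\Big(6C_1\big(2\theta^{-1}-\sqrt{\tau_i}\big)_+\Big)-1,
\]
where $\theta=\Theta(y)$ solves the scalar equation $\|y\|^2+\sum_i\mu_i(\theta)(y,e_i)^2=e^{-2k/\theta}$. Both sums are finite, and $C_1$ and $k$ are constants specified below.

By Theorem \ref{thm-null}(ii), when $y_e=0$ and $\Omega\setminus\overline\omega\neq\emptyset$, no bounded law, stationary or not, improves the radius $e^{-C/T}$ except in the value of $C$. Theorem \ref{thm-null}(i) is a by-product that carries the cost estimates of \cite{X-NS,BuT} over to our setting. The time in Theorem \ref{thm-main}(v) is not small for large data, so we do not address Lions' small-time global controllability problem.

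\section{Preliminary}
Throughout, $\zeta\in C^\infty([0,\infty);[0,1])$ is a fixed function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Functional framework}\leavevmode

\noindent(1) \textit{Nonlinear term.} We give $\calVs$ the norm $\|\nabla\cdot\|$ and set $\calB(u,v,w):=\int_\Omega(u\cdot\nabla)v\cdot w$. On $\calVs$,
\begin{equation}\label{tri}
\calB(u,v,v)=0,\qquad|\calB(u,v,w)|\le c_0\|\nabla u\|\|\nabla v\|\|\nabla w\|.
\end{equation}

\noindent(2) \textit{Stokes and Oseen operators.} Let $\mathbb P$ be the Leray projection and $A=-\mathbb P\Delta$ the Stokes operator, with $D(A)=H^2(\Omega)^d\cap\calVs$. Its eigenfunctions $e_i$ form an orthonormal basis of $\calH$, with eigenvalues $0<\tau_1\le\tau_2\le\cdots$. Comparison with the Dirichlet Laplacian gives $\#\{i:\tau_i\le\lambda\}\le C\lambda^{d/2}$. Define
\[
\langle\calA z,v\rangle:=(\nabla z,\nabla v)+\calB(y_e,z,v)+\calB(z,y_e,v),\qquad m:=\|\nabla y_e\|_{L^\infty},
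\]
so that
\begin{equation}\label{coer}
\langle\calA z,z\rangle+m\|z\|^2\ge\|\nabla z\|^2.
\end{equation}
The operators $\calA-A$ and $\calA^*-A$ are bounded from $\calVs$ to $\calH$. Hence $S_t:=e^{-t(\calA+m)}$ and $S_t^*$ are analytic contraction semigroups on $\calH$ whose generators have domain $D(A)$, and $\|S_t^*\|_{\calL(\calH,\calVs)}\le Ct^{-1/2}$ for $0<t\le1$.

\smallskip
\noindent(3) \textit{Spectral and observability estimates.} For $y_e=0$ we use the following result.

\begin{proposition}[{\cite[Theorem 3.1]{CSL}}]\label{prop-spec}
There is $C_1\ge1$ such that $\|v\|^2\le C_1e^{C_1\sqrt\lambda}\|1_\omega v\|^2$ for all $\lambda>0$ and all $v\in\operatorname{span}\{e_i:\tau_i\le\lambda\}$.
\end{proposition}

For general $y_e$ we introduce explicit actuators. Fix $\rho\in C_c^\infty((0,1)^d)$ with $\int\rho=1$. For $j\ge0$, let $\mathcal Q_j$ be the set of dyadic cubes $q=2^{-j}(n+(0,1)^d)$, $n\in\mathbb Z^d$, contained in $\omega$, and put $\rho_q(x):=2^{jd/2}\rho(2^jx-n)$. Let $E_j$ be the space of vector fields whose components are linear combinations of the $\rho_q$, $q\in\mathcal Q_j$, and of their first derivatives. Then $\dim E_j\le C2^{jd}$. Let $\Pi_j$ be the orthogonal projection of $L^2(\Omega)^d$ onto $E_j$, and set
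\[
J:=\sum_{j\ge0}e^{-2^j}\Pi_j.
\]
We have $0\le J\le I$ and $J=1_\omega J1_\omega$.

\begin{proposition}[Observability by local averages]\label{prop-obs}
There is $C_2>0$ such that
\[
\|S_T^*\phi\|^2\le e^{C_2/T}\int_0^T(JS_t^*\phi,S_t^*\phi)\,dt,\qquad T\in(0,1],\ \phi\in\calH.
\]
\end{proposition}

With $1_\omega$ in place of $J$, this is the estimate of Buffe--Takahashi \cite{BuT}. Appendix \ref{app} gives an independent proof of the stronger form above.

\subsection{Open loop and closed-loop systems}
From now on $z:=y-y_e$ and $z_0:=y_0-y_e$.

\begin{defi}[Solutions]\label{def-sol}
Let $I$ be an interval with $\min I=0$, and let $f\in L^2_{loc}(I;L^2)$. A solution is a function $z\in C_w(I;\calH)\cap L^2_{loc}(I;\calVs)$ with $z(0)=z_0$ such that
\[
z'+\calA z+\calB(z,z,\cdot)=1_\omega f\quad\text{in }L^1_{loc}(I;\calVs'),
\]
and such that, for some set $\calT\subset I$ of full measure containing $0$,
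\begin{equation}\label{energy}
\|z(t_2)\|^2\le\|z(t_1)\|^2+2\int_{t_1}^{t_2}\big[(1_\omega f,z)-\langle\calA z,z\rangle\big]dt,\qquad t_1\in\calT,\ t_2\ge t_1.
\end{equation}
It is a closed-loop solution if in addition $f(t)=U(t;z(t))$.
\end{defi}

Since $y_e$ is an admissible test function, \eqref{energy} is equivalent to the usual strong energy inequality for $y$. A solution restarted at a time of $\calT$ is again a solution. If $d=2$, solutions are continuous in $\calH$ and one can take $\calT=I$. We refer to \cite{CF,Temam} for this classical theory.

\begin{proposition}\label{prop-wp}
Let $0<T\le\infty$. Let $U:[0,T)\times\calH\to L^2(\Omega)^d$ be continuous, with $\|U(t;z)\|\le C(1+\|z\|)$ locally uniformly in $t$. Then for every $z_0\in\calH$ the closed-loop system has a solution on $[0,T)$. If $d=2$, it is unique as long as it stays in an open set on which $U$ is locally Lipschitz in $z$.
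\end{proposition}

\begin{proof}
The Galerkin approximations $z_n$ exist by Peano's theorem. By \eqref{coer} and Gronwall's lemma they are bounded in $L^\infty_{loc}\calH\cap L^2_{loc}\calVs$. By the Aubin--Lions lemma a subsequence converges in $\calH$, strongly for almost every $t$ and weakly for every $t$. Dominated convergence then gives $U(\cdot;z_n)\to U(\cdot;z)$ in $L^2_{loc}L^2$, so the equation and \eqref{energy} pass to the limit as they do for a given force. If $d=2$, the difference $v$ of two solutions $z,\tilde z$ satisfies $\frac d{dt}\|v\|^2\le C(1+\|\nabla z\|^2)\|v\|^2$ while both lie in a ball where $U$ is Lipschitz. This gives uniqueness.
\end{proof}

\subsection{Lyapunov functionals along weak solutions}
For $d=3$ the energy of a solution is not known to be continuous. The next lemma replaces both the chain rule and the usual continuity argument.

\begin{lemma}\label{lem-bar}
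Let $z$ be a solution on $[0,T]$. Let $a\in C^1([0,T])$ be positive, and let $M\in C^1([0,T];\calL(\calH,\calVs))$ with each $M(t)$ self-adjoint on $\calH$. Put $P:=I+M$, $\sfV:=a\,(Pz,z)$ and
\[
\calD:=\dot a\,(Pz,z)+a\big[(\dot Mz,z)-2\langle\calA z,Pz\rangle+2(1_\omega f,Pz)-2\calB(z,z,Mz)\big].
\]
Then $\calD\in L^1(0,T)$ and
\begin{equation}\label{chain}
\sfV(t_2)\le\sfV(t_1)+\int_{t_1}^{t_2}\calD\,dt,\qquad t_1\in\calT,\ t_2\ge t_1.
\end{equation}
Suppose moreover that $\sfV(0)\le l$ and that, for some $\eta>0$, we have $\calD\le0$ almost everywhere on $\{l<\sfV\le l+\eta\}$. Then $\sfV\le l$ on $[0,T]$.
\end{lemma}

\begin{proof}
The function $Mz$ is bounded in $\calVs$, so $\calD$ is integrable by \eqref{tri}. Let $\mathbb P_n$ be the projection onto the span of $e_1,\dots,e_n$, and $z_n:=\mathbb P_nz$. Then
\[
\tfrac d{dt}(Mz_n,z_n)=(\dot Mz_n,z_n)+2\langle z',\mathbb P_nMz_n\rangle .
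\]
We have $z'\in L^1\calVs'$, and $\mathbb P_nMz_n\to Mz$ in $\calVs$ boundedly and for every $t$. Hence $(Mz,z)$ is absolutely continuous with derivative $(\dot Mz,z)+2\langle z',Mz\rangle$.

Next write $\|z(t)\|^2=2\int_0^t[(1_\omega f,z)-\langle\calA z,z\rangle]+g(t)$. By \eqref{energy}, $g$ agrees at $t_1$, at $t_2$ and almost everywhere between them with a nonincreasing function. Integration by parts gives $[ag]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\dot ag$. Adding the absolutely continuous parts proves \eqref{chain}.

For the last assertion, suppose that $\sfV(t_2)>l$, and let $t_1:=\sup\{t\in\calT\cap[0,t_2]:\sfV(t)\le l\}$. Passing to the limit in \eqref{chain} gives
\[
\sfV(t)\le l+\int_{t_1}^t\calD\qquad\text{for all }t\ge t_1.
\]
Thus $t_1<t_2$, and $\sfV\le l+\eta$ on some interval $(t_1,t_1+h)\subset(t_1,t_2)$. On this interval $\sfV>l$ almost everywhere, by the definition of $t_1$. So $\calD\le0$ almost everywhere on it, and the last display gives $\sfV\le l$ there, a contradiction.
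\end{proof}

\section{Quantitative rapid stabilization}\label{sec-rap}
All our feedback laws come from the following object. The parameter $\theta$ plays the role of $\lambda^{-1/2}$, and a prime on an operator denotes $\partial_\theta$.

\begin{defi}[Admissible families]\label{def-adm}
Let $\theta_*\in(0,1]$. Let $\theta\mapsto M_\theta\in\calL(\calH,\calVs)$ and $\theta\mapsto K_\theta\in\calL(\calH,L^2(\Omega)^d)$ be of class $C^1$ on $(0,\theta_*]$. Assume that $M_\theta$ is self-adjoint on $\calH$, with $M_\theta\ge0$ and $M_\theta'\le0$. Put
\[
P_\theta:=I+M_\theta,\qquad N_\theta(z):=\theta^{-2}(P_\theta z,z)-(M_\theta'z,z).
\]
The family is admissible if there are $C_*\ge1$ and $c_*\in(0,1]$ such that, for all $\theta\in(0,\theta_*]$:
\begin{itemize}
\item[(A1)] $\|P_\theta\|_{\calL(\calH)}$, $\|M_\theta\|_{\calL(\calH,\calVs)}$ and $\|K_\theta\|$ are at most $e^{C_*/\theta}$, and the ranges of the $K_\vartheta$, $\vartheta\ge\theta$, span a space of dimension at most $C_*\theta^{-d}$;
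\item[(A2)] for all $z\in\calVs$,
\[
-2\langle\calA z,P_\theta z\rangle+2(1_\omega K_\theta z,P_\theta z)\le-\|\nabla z\|^2-c_*N_\theta(z).
\]
\end{itemize}
\end{defi}

The conditions involving $M'_\theta$ are not needed for rapid stabilization. They are what will allow $\theta$ to depend on the state.

\subsection{An explicit family for the fluid at rest}
\begin{proposition}\label{prop-rest}
Let $y_e=0$ and $\theta_*=1$. The family
\[
M_\theta z:=\sum_i\mu_i(\theta)(z,e_i)e_i,\qquad K_\theta:=-\frac1{2\theta^2}M_\theta,
\]
with $\mu_i(\theta)=\cosh\big(6C_1(2\theta^{-1}-\sqrt{\tau_i})_+\big)-1$, is admissible. Moreover,
\begin{equation}\label{free}
\langle\calA z,P_\theta z\rangle\ge\|\nabla z\|^2.
\end{equation}
\end{proposition}

\begin{proof}
Each $\mu_i$ is of class $C^1$, lies in $[0,e^{12C_1/\theta}]$, and vanishes when $\tau_i\ge4\theta^{-2}$. This gives the regularity, (A1) and \eqref{free}. Since $\sinh\le\cosh$, we have $0\le-M_\theta'\le12C_1\theta^{-2}P_\theta$.

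Put $\gamma:=\theta^{-2}/2$. By Young's inequality and Proposition \ref{prop-spec},
\[
2(1_\omega K_\theta z,P_\theta z)\le\gamma\|z\|^2-\gamma\|1_\omega M_\theta z\|^2
\le\gamma\|z\|^2-\gamma C_1^{-1}e^{-2C_1/\theta}\sum_i\mu_i^2(z,e_i)^2.
\]
If $\tau_i\le\theta^{-2}$, then $\mu_i\ge\frac14e^{6C_1/\theta}\ge4C_1e^{2C_1/\theta}\ge1$. Treating the cases $\tau_i\le\theta^{-2}$ and $\tau_i>\theta^{-2}$ separately, we get for every $i$
\[
\tau_i(1+\mu_i)+\gamma C_1^{-1}e^{-2C_1/\theta}\mu_i^2\ge\theta^{-2}(1+\mu_i).
\]
So the left side of (A2) is at most
\[
-\langle\calA z,P_\theta z\rangle-\theta^{-2}(P_\theta z,z)+\gamma\|z\|^2\le-\|\nabla z\|^2-\tfrac12\theta^{-2}(P_\theta z,z).
\]
This is (A2) with $c_*=(2+24C_1)^{-1}$.
\end{proof}

\subsection{A family for a general steady state}
\begin{proposition}\label{prop-gen}
An admissible family exists for every $y_e$.
\end{proposition}

\begin{proof}
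\textit{Step 1: a weighted minimal energy problem.} Let $B:=\mathbb PJ^{1/2}\in\calL(L^2(\Omega)^d,\calH)$, so that $\|B\|\le1$ and $\|B^*\phi\|^2=(J\phi,\phi)$. By Proposition \ref{prop-obs} and duality \cite[Section 2.3]{Coron}, the system $x'+(\calA+m)x=Bv$ can be steered from $z$ to $0$ in any time $T\le1$ with $\int_0^T\|v\|^2\le e^{C_2/T}\|z\|^2$. For $\theta\in(0,1]$ define
\[
(Q_\theta z,z):=\min\Big\{\int_0^\theta e^{\frac1{\theta-t}}\|v(t)\|^2dt:\ S_\theta z+\int_0^\theta S_{\theta-t}Bv(t)\,dt=0\Big\}.
\]
The minimizer is the element of least norm of a nonempty closed affine subspace, and it depends linearly on $z$. So this is a quadratic form. The constraint gives a lower bound, and steering to $0$ in time $\theta/2$ gives an upper bound:
\begin{equation}\label{Q-bounds}
\|S_\theta z\|^2\le(Q_\theta z,z)\le e^{(2C_2+2)/\theta}\|z\|^2.
\end{equation}
A competitor for $\theta$, extended by zero, is a competitor for every larger horizon. Also $\frac1{\theta-t}-\frac1\theta$ is nonincreasing in $\theta$. Therefore
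\begin{equation}\label{Q-mono}
\theta\mapsto e^{-1/\theta}Q_\theta\quad\text{is nonincreasing.}
\end{equation}

\textit{Step 2: regularity and the Riccati equation.} The link between minimal energy and Riccati equations is classical (see \cite{Sirbu}); we derive the form we need. Fix $\vartheta\in(0,\theta)$, and put $h:=\theta-\vartheta$ and $Z:=Q_\vartheta^{1/2}$. Splitting the control at time $h$ gives
\[
(Q_\theta z,z)=\min_v\Big\{\int_0^he^{\frac1{\theta-t}}\|v\|^2dt+\Big\|ZS_hz+Z\int_0^hS_{h-t}Bv\,dt\Big\|^2\Big\}.
\]
For a bounded operator $L$ between Hilbert spaces, $\min_v(\|v\|^2+\|x+Lv\|^2)=((I+LL^*)^{-1}x,x)$. Hence
\[
Q_\theta=S_h^*Z(I+ZG_hZ)^{-1}ZS_h,\qquad G_h:=\int_0^he^{-\frac1{\vartheta+t}}S_tBB^*S_t^*\,dt.
\]
The semigroups are analytic, so $Q\in C^1((0,1];\calL(\calH,\calVs))$. The choice $\vartheta=\theta/2$ gives
\begin{equation}\label{Q-smooth}
\|Q_\theta\|_{\calL(\calH,\calVs)}\le C\theta^{-1/2}\|Q_{\theta/2}\|\le e^{C/\theta}.
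\end{equation}
Differentiating in $h$ with $\vartheta$ fixed, we find for $z\in D(A)$, and then by density for $z\in\calVs$,
\begin{equation}\label{Ric}
(Q_\theta'z,z)=-2\langle\calA z,Q_\theta z\rangle-2m(Q_\theta z,z)-e^{-1/\theta}(JQ_\theta z,Q_\theta z).
\end{equation}
By \eqref{Q-mono}, $-Q_\theta'\ge\theta^{-2}Q_\theta$.

\textit{Step 3: $Q_\theta$ controls the low frequencies.} We claim that there is $C_3>0$ such that
\begin{equation}\label{interp}
\|z\|^2\le\theta^2\|\nabla z\|^2+e^{C_3/\theta}(Q_\theta z,z),\qquad z\in\calVs,\ \theta\in(0,1].
\end{equation}
We use the Dirichlet quotient, as in \cite{BardosTartar}. We may assume that $z\in D(A)$ and $\theta\|\nabla z\|<\|z\|$. The function $x(t):=S_tz$ solves $x'+Ax=g$ with $\|g\|\le C\|\nabla x\|$. While $x\ne0$, the quotient $\Lambda:=\|\nabla x\|^2/\|x\|^2$ satisfies
\[
\tfrac12\|x\|^2\dot\Lambda=(x',Ax-\Lambda x)=-\|Ax-\Lambda x\|^2+(g,Ax-\Lambda x)\le C\Lambda\|x\|^2.
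\]
Thus $\Lambda\le C\theta^{-2}$ for $t\le\theta$. By Poincar\'e's inequality, $\frac d{dt}\log\|x\|^2\ge-C\Lambda\ge-C_3\theta^{-2}$. So $x$ does not vanish on $[0,\theta]$, and $\|S_\theta z\|^2\ge e^{-C_3/\theta}\|z\|^2$. Now \eqref{Q-bounds} gives \eqref{interp}.

\textit{Step 4: the family.} Set $\theta_*:=(8m+8)^{-1/2}$ and
\[
M_\theta:=e^{C_3/\theta}Q_\theta,\qquad K_\theta:=-e^{-1/\theta}J_\theta Q_\theta,\qquad
J_\theta:=\sum_{j\ge0}\zeta(2^j\theta/n_0)e^{-2^j}\Pi_j.
\]
Since $\|J-J_\theta\|\le2e^{-n_0/\theta}$, we can fix $n_0$ so large that $2\|J-J_\theta\|\|Q_\theta\|\|P_\theta\|\le1$ for all $\theta\le1$. The sum defining $J_\theta$ only involves $2^j\le2n_0/\theta$. Together with \eqref{Q-smooth}, this gives (A1).

Fix $z\in\calVs$ and drop the index $\theta$. Put $X:=-e^{C_3/\theta}(Q'z,z)$, so that $X\ge\theta^{-2}(Mz,z)$. Then
\[
0\le-(M'z,z)=C_3\theta^{-2}(Mz,z)+X\le(C_3+1)X.
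\]
With \eqref{interp} we obtain
\begin{equation}\label{N-bound}
\theta^{-2}(Pz,z)\le2(\|\nabla z\|^2+X),\qquad N_\theta(z)\le(C_3+3)(\|\nabla z\|^2+X).
\end{equation}
Let $f:=-e^{-1/\theta}JQz$ be the untruncated control, and $\Gamma:=-(f,Qz)$. Then $\|f\|^2\le\Gamma$, because $J^2\le J$. By \eqref{Ric} and \eqref{coer},
\begin{align*}
-2\langle\calA z,Mz\rangle+2(f,Mz)&=-X+2m(Mz,z)-e^{C_3/\theta}\Gamma,\\
-2\langle\calA z,z\rangle+2(f,z)&\le-2\|\nabla z\|^2+(2m+1)\|z\|^2+\Gamma.
\end{align*}
Replacing $f$ by $Kz=1_\omega Kz$ changes the sum of the left sides by at most $\|z\|^2$. By \eqref{N-bound} and the choice of $\theta_*$, the left side of (A2) is therefore at most
\[
-2\|\nabla z\|^2-X+(2m+2)(Pz,z)\le-\|\nabla z\|^2-\tfrac12(\|\nabla z\|^2+X).
\]
This gives (A2) with $c_*=(2C_3+6)^{-1}$.
\end{proof}

For the rest of the paper we fix an admissible family, namely that of Proposition \ref{prop-rest} when $y_e=0$. By \eqref{tri} and (A1),
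\begin{equation}\label{nonlin}
2|\calB(z,z,M_\theta z)|\le2c_0e^{C_*/\theta}\|z\|\,\|\nabla z\|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-rap}]
Take $\theta:=\min\{\theta_*,\sqrt{c_*/2}\}\lambda^{-1/2}$ and $\mathcal F_\lambda:=K_\theta$. Apply Lemma \ref{lem-bar} to $\sfV(t)=e^{2\lambda t}(P_\theta z,z)$. Since $c_*\theta^{-2}\ge2\lambda$, (A2) and \eqref{nonlin} show that $\calD\le0$ whenever $\sfV\le r^2$, where $r:=(2c_0)^{-1}e^{-C_*/\theta}$. If $e^{C_*/\theta}\|z_0\|^2<r^2$, the lemma with $l=\sfV(0)$ yields
\[
e^{2\lambda t}\|z(t)\|^2\le\sfV(0)\le e^{C_*/\theta}\|z_0\|^2.
\]
The bounds on $f$ and on the rank follow from (A1).
\end{proof}

\section{Quantitative null controllability with cost estimates}\label{sec-null}
\subsection{Choice of constants and upper bound}
Given $\alpha\in(0,1)$, choose
\begin{equation}\label{const}
k:=\frac{2C_*}{1-\alpha},\qquad\nu:=\frac{c_*}{4k},\qquad\theta_0\in(0,\theta_*]\ \text{ with }\ 4c_0e^{-C_*/\theta_0}\le1,
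\end{equation}
and define
\[
V_\theta(z):=e^{2k/\theta}(P_\theta z,z),\qquad0<\theta\le\theta_0.
\]
By (A1) and because $M'_\theta\le0$,
\begin{equation}\label{V-prop}
e^{2k/\theta}\|z\|^2\le V_\theta(z)\le e^{2(k+C_*)/\theta}\|z\|^2,\qquad\partial_\theta V_\theta(z)\le-V_\theta(z).
\end{equation}

\begin{lemma}\label{lem-D}
Let $\theta_1\in(0,\theta_0]$, and let either $\vartheta(t)=\theta_1-\nu t$ or $\vartheta(t)\equiv\theta_1$. Let $z$ be a solution with control $f$. For $\sfV(t)=V_{\vartheta(t)}(z(t))$, the function $\calD$ of Lemma \ref{lem-bar} satisfies
\begin{equation}\label{D-bound}
\calD\le-\frac{c_*}2\sfV+2e^{2k/\vartheta}\|f-K_\vartheta z\|\,\|P_\vartheta z\|
\end{equation}
at almost every time at which $\vartheta>0$ and $\sfV\le4$. Here $K$ may be replaced by any family that satisfies \textup{(A2)} for $\theta\le\theta_1$.
\end{lemma}

\begin{proof}
If $\sfV\le4$, then $\|z\|\le2e^{-k/\vartheta}\le 2e^{-2C_*/\vartheta}$, so the right side of \eqref{nonlin} is at most $\|\nabla z\|^2$. The terms of $\calD$ containing $\dot a$ and $\dot M$ add up to at most
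\[
\nu e^{2k/\vartheta}\big[2k\vartheta^{-2}(P_\vartheta z,z)-(M_\vartheta'z,z)\big]\le\frac{c_*}2e^{2k/\vartheta}N_\vartheta(z).
\]
We conclude by (A2) and the inequality $e^{2k/\vartheta}N_\vartheta(z)\ge\sfV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-null}(i)]
Take $\alpha=1/2$, $T_1:=\theta_0T$, $\theta_1:=\nu T_1$ and $\vartheta(t):=\theta_1-\nu t$. By Proposition \ref{prop-wp} there is a solution on $[0,T_1)$ with $f=K_{\vartheta(t)}z$. If $\|z_0\|\le e^{-(k+C_*)/\theta_1}$, then $\sfV(0)\le1$, and Lemmas \ref{lem-bar} and \ref{lem-D} give $\sfV(t)\le\sfV(0)$. Hence
\[
\|z(t)\|\le e^{-k/\vartheta(t)},\qquad\|f(t)\|\le e^{(C_*-k)/\vartheta(t)}\sfV(0)^{1/2}\le e^{(k+C_*)/\theta_1}\|z_0\|.
\]
So $z(t)\to0$ as $t\to T_1$, and $z\in L^2(0,T_1;\calVs)$ by \eqref{energy}. It remains to extend $z$ and $f$ by zero.
\end{proof}

\subsection{Optimality of the radius}
The pressure transmits the control instantly. The vorticity, however, solves a local equation, and the effect of the control on it away from $\omega$ is $O(e^{-c/T})$.

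\begin{proof}[Proof of Theorem \ref{thm-null}(ii)]
Take a ball $\Omega'\Subset\Omega\setminus\overline\omega$ and a divergence free $\xi\in C_c^\infty(\Omega')^d$ with $\|\xi\|=1$. Then $\curl\xi\ne0$. Let $\eps\le1$ and $\|f\|_{L^2L^2}\le1$. Strong solutions obey
\[
\tfrac d{dt}\|\nabla y\|^2+\|Ay\|^2\le C\|f\|^2+C\|\nabla y\|^6.
\]
By local existence and weak--strong uniqueness \cite{CF,Temam}, there is therefore $T_*\in(0,1]$ such that, if $T\le T_*$,
\[
\|y\|_{C([0,T];H^1)}+\|y\|_{L^2(0,T;H^2)}\le C,\qquad\text{and so}\qquad\int_0^T\|y\|_{L^\infty}^2dt\le C.
\]
Here and below, the constants and $T_*$ do not depend on $\eps$, $f$ or $T$. It is enough to treat $T\le T_*$.

In $\Omega'$ the vorticity $w=\curl y$ solves a linear equation
\begin{equation}\label{vort}
w_t-\Delta w=\dv\mathsf N(y,w),
\end{equation}
where $\mathsf N$ is a constant bilinear map. Let $w^1$ solve \eqref{vort} in $\Omega'$, with the same $y$, with zero boundary values, and with $w^1(0)=\eps\curl\xi$. The energy estimate gives $\|w^1(t)\|\le C\eps$. Testing with $\curl\xi$ gives $|\frac d{dt}(w^1,\curl\xi)|\le C\eps$. After decreasing $T_*$,
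\begin{equation}\label{w1}
(w^1(T),\curl\xi)\ge\tfrac\eps2\|\curl\xi\|^2.
\end{equation}

The difference $v:=w-w^1$ solves \eqref{vort}, vanishes at $t=0$, and is bounded in $L^\infty(0,T;L^2(\Omega'))$. Choose $\sigma,\chi\in C_c^\infty(\Omega';[0,1])$ with $\sigma=1$ on $\supp\xi$ and $\chi=1$ near $\supp\sigma$. For $\mu>0$, the weight $\varrho:=\chi e^{\mu\sigma}$ satisfies $|\nabla\varrho|\le C\mu\varrho+C$. Multiplying the equation of $v$ by $\varrho^2v$ and using Young's inequality, we get
\[
\tfrac d{dt}\|\varrho v\|^2\le C_4\big(\mu^2+\|y\|_{L^\infty}^2\big)\|\varrho v\|^2+C.
\]
Hence $\|\varrho v(T)\|^2\le Ce^{C_4\mu^2T}$. If $y(T)=0$, then $v(T)=-w^1(T)$, and \eqref{w1} gives $\eps^2e^{2\mu}\le Ce^{C_4\mu^2T}$. The choice $\mu=1/(C_4T)$ yields $\eps^2\le Ce^{-1/(C_4T)}$, which proves the claim for small $\eps$.
\end{proof}

\section{Small-time stabilization by a stationary feedback law}\label{sec-fin}
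We keep the constants \eqref{const}. Let $\mathcal O:=\{z\in\calH:V_{\theta_0}(z)<1\}$, an open neighborhood of $0$. For $z\ne0$, \eqref{V-prop} shows that $\theta\mapsto V_\theta(z)$ is strictly decreasing and tends to $+\infty$ as $\theta\to0$. For $z\in\mathcal O\setminus\{0\}$ we can thus define $\Theta(z)\in(0,\theta_0)$ by
\[
V_{\Theta(z)}(z)=1.
\]
We put $\Theta(z):=\theta_0$ for $z\notin\mathcal O$. The feedback law is
\begin{equation}\label{def-U}
U(z):=\widehat K_{\Theta(z)}z\quad(z\ne0),\qquad U(0):=0,\qquad\text{where }\ \widehat K_\theta:=\zeta(4\theta/\theta_0)K_\theta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Step 1 establishes the properties of $U$. Steps 2 and 3 show that solutions stay inside a shrinking ellipsoid. Steps 4 and 5 deduce the local and the global statements.

\smallskip
\textit{Step 1: regularity and size of $U$.} By \eqref{V-prop} and the implicit function theorem, $\Theta$ and $U$ are $C^1$ on $\mathcal O\setminus\{0\}$. Also $U=0$ on the open set $\{V_{\theta_0/2}>1\}$, which contains $\calH\setminus\mathcal O$. So $U$ is $C^1$ on $\calH\setminus\{0\}$. For $z\in\mathcal O\setminus\{0\}$ we have $\|z\|\le e^{-k/\Theta(z)}<1$, and therefore
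\[
\|U(z)\|\le e^{C_*/\Theta(z)}\|z\|\le\|z\|^{1-C_*/k}\le\|z\|^\alpha.
\]
This proves \eqref{U-bound} and the continuity at $0$. Global solutions exist by Proposition \ref{prop-wp}. If $\|z\|\ge r$ and $U(z)\ne0$, then $\Theta(z)\ge k/|\log r|$, so (iv) follows from (A1).

\smallskip
\textit{Step 2: locating $\Theta$.} For $\theta\in(0,\theta_0]$ and $\eta>0$,
\begin{equation}\label{locate}
1<V_\theta(z)\le1+\eta\quad\Longrightarrow\quad\theta\le\Theta(z)\le\theta+\eta.
\end{equation}
The first inequality follows from monotonicity. For the second, note that $V_{\Theta(z)}(z)\ge1$ and $\partial_\theta\log V_\theta(z)\le-1$. Hence $\Theta(z)-\theta\le\log V_\theta(z)\le\eta$.

\smallskip
\textit{Step 3: extinction.} Let $\theta_1\in(0,\theta_0]$ be such that
\begin{equation}\label{hyp}
\widehat K_\theta\text{ satisfies (A2) for all }\theta\le\theta_1.
\end{equation}
We claim that every closed-loop solution with $V_{\theta_1}(z_0)\le1$ satisfies
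\begin{equation}\label{ext}
\|z(t)\|\le\exp\Big(-\frac k{\theta_1-\nu t}\Big)\ \text{ for }t<\frac{\theta_1}\nu,\qquad z(t)=0\ \text{ for }t\ge\frac{\theta_1}\nu.
\end{equation}

Let $\vartheta$ be either of the two functions in Lemma \ref{lem-D}, and let $\sfV(t)=V_{\vartheta(t)}(z(t))$. Fix $T'>0$ with $\vartheta(T')>0$, and let $\eta\in(0,1]$. The map $\theta\mapsto\widehat K_\theta$ is Lipschitz on $[\vartheta(T'),\theta_0]$. At a time $t\le T'$ with $1<\sfV(t)\le1+\eta$, we have $\|z\|\le2$, and \eqref{locate} gives
\[
\|U(z)-\widehat K_\vartheta z\|=\|(\widehat K_{\Theta(z)}-\widehat K_\vartheta)z\|\le C'\eta,
\]
where $C'$ depends on $\vartheta(T')$ but not on $\eta$ or $t$. By \eqref{D-bound}, applied with $\widehat K$, we get $\calD\le-c_*/2+C''\eta$ at almost every such time, with $C''$ also independent of $\eta$ and $t$. For small $\eta$, Lemma \ref{lem-bar} with $l=1$ gives $\sfV\le1$ on $[0,T']$. Since $T'$ is arbitrary,
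\begin{equation}\label{inv}
V_{\theta_1-\nu t}(z(t))\le1\ \text{ for }t<\theta_1/\nu,\qquad V_{\theta_1}(z(t))\le1\ \text{ for }t\ge0.
\end{equation}
The first inequality gives the first part of \eqref{ext}.

Now restart the solution at a time $t_1\in\calT$ with $t_1<\theta_1/\nu$, and apply the second inequality of \eqref{inv} with $\theta_1-\nu t_1$ in place of $\theta_1$. This gives $\|z(t)\|\le e^{-k/(\theta_1-\nu t_1)}$ for all $t\ge t_1$. Letting $t_1\to\theta_1/\nu$ completes the proof of \eqref{ext}.

\smallskip
\textit{Step 4: proof of (i)--(iii).} Condition \eqref{hyp} holds for every $\theta_1\le\theta_0/4$, because $\widehat K=K$ there. Letting $\theta_1\to0$ in \eqref{ext} shows that the only solution starting from $0$ is $0$. For $d=2$, Proposition \ref{prop-wp} gives uniqueness until the solution reaches $0$, and it stays there afterwards. This completes (i).

Let $C:=(k+C_*)\max\{1/\nu,4/\theta_0\}$, $T\in(0,1]$ and $0<\|z_0\|\le e^{-C/T}$. Put
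\[
\theta_1:=\frac{k+C_*}{\log(1/\|z_0\|)},\qquad T_0:=\frac{\theta_1}\nu.
\]
Then $\theta_1\le\theta_0/4$ and $T_0\le T$, and $V_{\theta_1}(z_0)\le1$ by \eqref{V-prop}. So \eqref{ext} gives (ii). Since $k/(k+C_*)\ge\alpha$, it also gives, for $t<T_0$,
\[
\|z(t)\|\le\|z_0\|^{\frac k{k+C_*}\cdot\frac{T_0}{T_0-t}}\le\|z_0\|^{\alpha T/(T-t)}.
\]
This proves (iii).

\smallskip
\textit{Step 5: proof of (v).} Let $y_e=0$. For $\theta\in[\theta_0/4,\theta_0]$ we have $N_\theta(z)\le C\|\nabla z\|^2$. By \eqref{free}, after decreasing $c_*$, inequality (A2) holds on this interval with $K_\theta$ replaced by $0$. It is affine in $K_\theta$, so it also holds for $\widehat K_\theta$. Decreasing $c_*$ changes $\nu$, but not $k$, $\theta_0$ or $U$. Thus \eqref{hyp} holds with $\theta_1=\theta_0$. By Step 3, a solution that lies in $\mathcal O$ at a time $t_1\in\calT$ vanishes for $t\ge t_1+\theta_0/\nu$.

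Let $r_1\in(0,1)$ be such that $\{\|z\|\le r_1\}\subset\mathcal O$, and put $t_*:=1+\tau_1^{-1}\log\big((1+\|z_0\|)/r_1\big)$. Suppose that $z(t)\notin\mathcal O$ for all $t\in\calT\cap[0,t_*]$. Then $f=0$ almost everywhere on $[0,t_*]$. Inequality \eqref{chain} with $M=0$ and $a=e^{2\tau_1t}$ gives $\|z(t)\|\le e^{-\tau_1t}\|z_0\|\le r_1$ on $[t_*-1,t_*]$, a contradiction. Hence $z(t)=0$ for $t\ge t_*+\theta_0/\nu$, which is (v) after enlarging $C$.
\end{proof}

\appendix
\section{Proof of the observability estimate}\label{app}
We never estimate the pressure. Interior Carleman estimates for the vorticity and the velocity control the solution up to a distance of order $\delta$ from $\partial\Omega$. The energy identity and Hardy's inequality then show that the solution cannot concentrate in the remaining layer.

Fix nonempty open sets $\omega_0\Subset\omega_1\Subset\omega$. By the Fursikov--Imanuvilov lemma (\cite[Lemma 1.1]{FI}; see also \cite[Section 2.5]{Coron}), there is $\psi\in C^\infty(\overline\Omega)$ with $0<\psi\le1$ in $\Omega$, $\psi=0$ on $\partial\Omega$, and $\nabla\psi\ne0$ on $\overline\Omega\setminus\omega_0$. We write $\iint$ for integrals over $(0,T)\times\Omega$.

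\subsection{An interior Carleman estimate}
We add a convex logarithmic term to the classical weight, so that no power of $\delta$ is lost near the boundary. Convexification of this kind is familiar in unique continuation; see \cite{KT}. Passing to local averages by Poincar\'e's inequality is a standard device for finite dimensional feedback; see \cite{AT}.

\begin{lemma}\label{lem-carl}
There are $\beta\ge1$, $R_0\ge4$, $\kappa\in(0,1)$ and $C>0$ with the following property. Let $R\ge R_0$, $\delta\in(0,1]$, $s:=R/\delta$ and $\calE:=\exp(2se^{\beta\psi})$. Let $j$ be the integer with $\kappa/(2s)<2^{-j}\le\kappa/s$. Let $\ell\in C^1([0,T])$ satisfy $|\ell|\le\delta^{-2}$ and $|\dot\ell|\le\delta^{-3}$. Let $n\in\{1,2\}$, $\iota\in\{0,1\}$ and $\mathcal P:=\iota(\partial_t-\ell)-\Delta$. Then every $v\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ with compact support in $(0,T)\times\{\psi\ge\delta\}$ satisfies
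\[
\iint(s+\psi^{-2})\psi^{-2n}\calE\,(s^2v^2+|\nabla v|^2)\le C\iint\psi^{-2n}\calE\,|\mathcal Pv|^2+e^{Cs}\int_0^T\sum_{q\in\mathcal Q_j,\,q\subset\omega_1}(v,\rho_q)^2dt.
\]
\end{lemma}

\begin{proof}
Put $h(r):=se^{\beta r}-n\log r$, $\Phi:=h(\psi)$ and $W:=e^\Phi v$, so that $e^{2\Phi}=\psi^{-2n}\calE$. Derivatives of $h$ are evaluated at $\psi$. Until $\beta$ is fixed, only the constants written $C_\beta$ depend on it. On $\{\psi\ge\delta\}$ we have $1\le\psi^{-1}\le s/R$, and so
\[
s/2\le h'\le C_\beta s,\qquad h'\le h''/\beta,\qquad s+\psi^{-2}\le h''\le C_\beta(s+\psi^{-2}).
\]
Also $|h^{(i)}|\le C_\beta(s+\psi^{-i})$ for $1\le i\le4$. It follows that
\begin{equation}\label{errors}
|\Delta^2\Phi|+|\Delta(h''(\psi))|+(h'')^2+h''|\ell|+|\dot\ell|\le C_\beta R^{-1}h''(h')^2.
\end{equation}
Write $e^\Phi\mathcal Pv=\mathsf SW+\mathsf AW$, where
\[
\mathsf S:=-\Delta-|\nabla\Phi|^2-\iota\ell,\qquad\mathsf A:=\iota\partial_t+2\nabla\Phi\cdot\nabla+\Delta\Phi.
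\]
Integration by parts gives the identities
\begin{align*}
2\iint\mathsf SW\,\mathsf AW&=\iint4D^2\Phi(\nabla W,\nabla W)+\big(4D^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi+\iota\dot\ell\,\big)W^2,\\
\iint h''|\nabla W|^2&=\iint h''W\,\mathsf SW+\big(\tfrac12\Delta(h''(\psi))+h''|\nabla\Phi|^2+\iota\ell h''\big)W^2.
\end{align*}
Let $X:=\iint h''(h')^2W^2$ and $Y:=\iint h''|\nabla W|^2$, and let $X_0$ be the part of $X$ over $\omega_0$. We have $D^2\Phi=h''\nabla\psi\otimes\nabla\psi+h'D^2\psi$, and $|\nabla\psi|$ is bounded below outside $\omega_0$. So the two identities and \eqref{errors} give, for some $c>0$ depending only on $\psi$,
\begin{align*}
cX&\le2\iint\mathsf SW\,\mathsf AW+C\beta^{-1}(X+Y)+C_\beta R^{-1}X+CX_0,\\
Y&\le\iint|\mathsf SW|^2+(C+C_\beta R^{-1})X.
\end{align*}
Fix $\beta$ large, and then $R_0$ large. Since $2\,\mathsf SW\mathsf AW+|\mathsf SW|^2\le|e^\Phi\mathcal Pv|^2$, we obtain $X+Y\le C\iint|e^\Phi\mathcal Pv|^2+CX_0$. As $e^\Phi\nabla v=\nabla W-W\nabla\Phi$, this is the stated inequality with last term $Cs^3\int_0^T\!\int_{\omega_0}e^{2\Phi}v^2$.

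For small $\kappa$, the dyadic cubes of side $2^{-j}$ that meet $\omega_0$ lie in $\omega_1$. On each of them $\Phi$ oscillates by at most $C$, and Poincar\'e's inequality gives
\[
\int_qv^2\le C\kappa^2s^{-2}\int_q|\nabla v|^2+C(v,\rho_q)^2.
\]
The gradient terms contribute at most $C\kappa^2s\iint e^{2\Phi}|\nabla v|^2$, with $C$ independent of $\kappa$. For small $\kappa$ the left side absorbs them.
\end{proof}

\subsection{Proof of Proposition \ref{prop-obs}}
Since $\psi$ is comparable to the distance to $\partial\Omega$, Hardy's inequality gives $C_H\ge1$ such that
\begin{equation}\label{hardy}
\int_{\{\psi\le3\delta\}}|u|^2\le C_H\delta^2\|\nabla u\|^2,\qquad u\in\calVs,\ \delta>0.
\end{equation}
Put $\eps:=1/(4C_H)$. Let $L\ge1$ be so large that $\psi\ge2/L$ on $\omega_1$, and let $\delta:=T/L$. The value of $L$ is fixed in Step 3, and the constants $C$ do not depend on it. Set
\[
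g(t):=-\frac{\eps(t-T/2)^2}{\delta^2T},\qquad\ell:=\dot g,\qquad\text{so that}\quad|\ell|\le\eps\delta^{-2},\quad|\dot\ell|\le\delta^{-3}.
\]
Choose $\eta\in C_c^\infty((0,T);[0,1])$ with $\eta=1$ on $[T/4,3T/4]$ and $|\dot\eta|\le C/T$. For $\phi(t):=S_t^*\phi(0)$, put $u:=\eta e^g\phi$ and $F:=\dot\eta e^g\phi$. These are smooth in time with values in $D(A)$, and
\begin{equation}\label{eq-u}
u_t-\ell u-\Delta u+mu-(y_e\cdot\nabla)u-\sum_i(y_e)_i\nabla u_i+\nabla\pi=F,\qquad\dv u=0.
\end{equation}
Here $y_e\cdot u$ has been included in the pressure $\pi$. For $w:=\curl u$, we deduce
\begin{equation}\label{eq-w}
|(\partial_t-\ell-\Delta)w|\le C(|\nabla w|+|\nabla u|+|\nabla F|),\qquad|\Delta u|\le C|\nabla w|.
\end{equation}
By interior parabolic regularity, $w$ belongs to $H^1L^2\cap L^2H^2$ locally in $\Omega$. Define
\[
\mathcal N:=\iint\big(|u|^2+\delta^2|\nabla u|^2+\delta^41_{\{\psi\ge\delta\}}|\nabla w|^2\big),\qquad
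\mathcal R:=\int_0^T\big(\|\nabla F\|^2+(Ju,u)\big)dt.
\]

\textit{Step 1: the boundary layer.} Testing \eqref{eq-u} with $u$ and using \eqref{coer} gives
\[
\delta^2\iint|\nabla u|^2\le2\eps\iint|u|^2+C\mathcal R.
\]
By \eqref{hardy} and the choice of $\eps$, it follows that $\iint|u|^2\le2\iint1_{\{\psi\ge3\delta\}}|u|^2+C\mathcal R$. Testing the equation of $w$ with $(1-\zeta(2\psi/\delta))^2w$ gives
\[
\iint1_{\{\psi\ge\delta\}}|\nabla w|^2\le C\delta^{-2}\iint|\nabla u|^2+C\mathcal R.
\]
Together these yield
\begin{equation}\label{layer}
\mathcal N\le C\iint1_{\{\psi\ge3\delta\}}|u|^2+C\mathcal R.
\end{equation}

\textit{Step 2: the interior.} Let $R\ge R_0$ and $s=R/\delta$. Until $R$ is fixed, the constants do not depend on it. Put $\chi:=1-\zeta(\psi/\delta)$, $\tilde u:=\chi u$, $\tilde w:=\chi w$ and $\Sigma:=\{\delta\le\psi\le2\delta\}$. By \eqref{eq-w},
\begin{align*}
|(\partial_t-\ell-\Delta)\tilde w|&\le C(|\nabla\tilde w|+|\nabla\tilde u|+\chi|\nabla F|)+C1_\Sigma\big(\delta^{-1}|\nabla w|+\delta^{-2}|\nabla u|+\delta^{-1}|u|\big),\\
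|\Delta\tilde u|&\le C|\nabla\tilde w|+C1_\Sigma\big(\delta^{-1}|\nabla u|+\delta^{-2}|u|\big).
\end{align*}
Apply Lemma \ref{lem-carl} to the components of $\tilde w$ with $(n,\iota)=(1,1)$, and to those of $\tilde u$ with $(n,\iota)=(2,0)$. Call the sums of the left sides $I_w$ and $I_u$.

Since $\chi=1$ on $\omega_1$, each average in the lemma is the scalar product of $u$ with an element of $E_j$ of norm at most $C2^j$. There are at most $C2^{jd}$ such averages, $\|\Pi_ju\|^2\le e^{2^j}(Ju,u)$, and $2^j\le2s/\kappa$. So the averages contribute at most $e^{Cs}\mathcal R$. Let $\calE_2\geq 1$ be the value of $\calE$ at $\psi=2\delta$. Using $\psi\le1$ and $\delta^{-1}\le s$, we obtain
\begin{align*}
I_w&\le Cs^{-1}(I_w+I_u)+C\delta^{-8}\calE_2\,\mathcal N+e^{Cs}\mathcal R,\\
I_u&\le CI_w+C\delta^{-8}\calE_2\,\mathcal N+e^{Cs}\mathcal R.
\end{align*}
In the second line we used that $I_w$ controls $\iint\psi^{-4}\calE|\nabla\tilde w|^2$. Since $s\ge R$, for large $R$ these inequalities give $I_u\le C\delta^{-8}\calE_2\,\mathcal N+e^{Cs}\mathcal R$.

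The function $r\mapsto r^{-6}\exp(2se^{\beta r})$ is increasing for $r\ge3\delta$, and $2s(e^{3\beta\delta}-e^{2\beta\delta})\ge2R$. Hence $s^2\psi^{-6}\calE\ge3^{-6}\delta^{-8}e^{2R}\calE_2$ on $\{\psi\ge3\delta\}$, and
\[
\iint1_{\{\psi\ge3\delta\}}|u|^2\le Ce^{-2R}\mathcal N+e^{Cs}\mathcal R.
\]
We insert this in \eqref{layer} and fix $R$ large. The result is
\begin{equation}\label{u-est}
\iint|u|^2\le\mathcal N\le e^{C/\delta}\mathcal R.
\end{equation}

\textit{Step 3: telescoping.} Let $b:=\eps L^2/32$. Then $2g\ge-b/T$ for $|t-T/2|\le T/8$, and $2g\le-4b/T$ on $\supp\dot\eta$. By \eqref{coer}, $\|\phi(t)\|$ is nonincreasing and $\int_0^T\|\nabla\phi\|^2\le\|\phi(0)\|^2$. So \eqref{u-est} gives
\[
\frac T4e^{-b/T}\|\phi(T)\|^2\le e^{CL/T}\Big(CT^{-2}e^{-4b/T}\|\phi(0)\|^2+\int_0^T(J\phi,\phi)\,dt\Big).
\]
Since $b$ is quadratic in $L$, we can fix $L$ so that, for all $T\in(0,1]$,
\[
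e^{-2b/T}\|\phi(T)\|^2-e^{-4b/T}\|\phi(0)\|^2\le\int_0^T(J\phi,\phi)\,dt.
\]
Following Miller \cite{Miller}, we apply this on the intervals $(2^{-i}T,2^{1-i}T)$, $i\ge1$, and add. The left sides telescope to $e^{-4b/T}\|\phi(T)\|^2$. This proves Proposition \ref{prop-obs} with $C_2=4b$. \qed

\begin{thebibliography}{99}
\bibitem{AT} A. Azouani and E. S. Titi. Feedback control of nonlinear dissipative systems by finite determining parameters---a reaction-diffusion paradigm. \emph{Evol. Equ. Control Theory}, 3:579--594, 2014.

\bibitem{BRS} V. Barbu, S. S. Rodrigues, and A. Shirikyan. Internal exponential stabilization to a nonstationary solution for 3D Navier--Stokes equations. \emph{SIAM J. Control Optim.}, 49:1454--1478, 2011.

\bibitem{BaT} V. Barbu and R. Triggiani. Internal stabilization of Navier--Stokes equations with finite-dimensional controllers. \emph{Indiana Univ. Math. J.}, 53:1443--1494, 2004.

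\bibitem{BardosTartar} C. Bardos and L. Tartar. Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines. \emph{Arch. Ration. Mech. Anal.}, 50:10--25, 1973.

\bibitem{BuT} R. Buffe and T. Takahashi. A global Carleman inequality for the Oseen system. 2025. The observability estimate is quoted in \cite[Section 1.4]{XXZ}.

\bibitem{CGPP} C. Calle, P. Guzm\'an, H. Parada, and J. Prada. Rapid stabilization for Stokes and Navier--Stokes systems with localized disturbance. arXiv:2610.31790, 2026.

\bibitem{CSL} F. W. Chaves-Silva and G. Lebeau. Spectral inequality and optimal cost of controllability for the Stokes system. \emph{ESAIM Control Optim. Calc. Var.}, 22:1137--1162, 2016.

\bibitem{CF} P. Constantin and C. Foias. \emph{Navier--Stokes equations}. University of Chicago Press, 1988.

\bibitem{Coron} J.-M. Coron. \emph{Control and nonlinearity}. American Mathematical Society, 2007.

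\bibitem{CN} J.-M. Coron and H.-M. Nguyen. Null controllability and finite time stabilization for the heat equations with variable coefficients in space in one dimension via backstepping approach. \emph{Arch. Ration. Mech. Anal.}, 225:993--1023, 2017.

\bibitem{FLO} K. Fenza, M. Labbadi, and M. Ouzahra. On finite- and fixed-time stabilization of abstract nonlinear systems with well-posedness guarantees. arXiv:2509.14376, 2025.

\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov, and J.-P. Puel. Local exact controllability of the Navier--Stokes system. \emph{J. Math. Pures Appl.}, 83:1501--1542, 2004.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov. \emph{Controllability of evolution equations}. Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{KT} H. Koch and D. Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.}, 54:339--360, 2001.

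\bibitem{Kor} V. I. Korobov. A general approach to the solution of the bounded control synthesis problem in a controllability problem. \emph{Mat. Sb.}, 109(151):582--606, 1979.

\bibitem{Miller} L. Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14:1465--1485, 2010.

\bibitem{PCR} A. Polyakov, J.-M. Coron, and L. Rosier. On boundary finite-time feedback control for heat equation. \emph{20th IFAC World Congress}, Toulouse, 2017.

\bibitem{Sirbu} M. S\^irbu. A Riccati equation approach to the null controllability of linear systems. \emph{Commun. Appl. Anal.}, 6:163--177, 2002.

\bibitem{Temam} R. Temam. \emph{Navier--Stokes equations: theory and numerical analysis}. North-Holland, 1984.

\bibitem{X-heat} S. Xiang. Quantitative rapid and finite time stabilization of the heat equation. \emph{ESAIM Control Optim. Calc. Var.}, 30, Paper No. 40, 2024.

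\bibitem{X-NS} S. Xiang. Small-time local stabilization of the two-dimensional incompressible Navier--Stokes equations. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 2023. doi:10.4171/AIHPC/70; arXiv:2010.13696.

\bibitem{XXZ} S. Xiang, Y. Xiao, and C. Zhang. Quantitative rapid stabilization for parabolic equations via the linear quadratic theory. arXiv:2606.09063, 2026.
\end{thebibliography}
\end{document}
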